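\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\GF}{\mathcal{GF}}
\newcommand{\QD}{\mathcal{QD}}
\newcommand{\Rep}{\mathcal{R}}
\newcommand{\Coc}{\mathcal{H}}
\newcommand{\III}{I\!\!I\!\!I}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Area}{Area}

\title[A variational formula for the dual volume]{A variational formula for the dual volume of geometrically finite hyperbolic $3$-manifolds}
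\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp inequality between the convex cores of any two geometrically finite hyperbolic structures on a $3$-manifold, and we determine its equality case. It expresses the dual volume as a Legendre transform of the volume, and it holds with compressible boundary and with cusps. Mazzoli's theorem on the infimum of the dual volume is the limiting case in which one of the two bending laminations tends to zero. We also deduce that a geometrically finite manifold is determined by the metric on the boundary of its convex core, a fact that was known only in the convex co-compact case.
\end{abstract}

\maketitle

\section*{Introduction}

Let $N$ be a compact, connected, orientable $3$-manifold whose interior admits a complete hyperbolic metric. We assume that the union $S$ of its boundary components of genus at least $2$ is non-empty, and we write $\GF(N)$ for the set of isotopy classes of geometrically finite structures on the interior of $N$. The boundary of the convex core $CM$ of a structure $M\in\GF(N)$ carries a hyperbolic metric $m$ and a bending measured lamination $\mu$. We regard $\mu$ as a lamination on $S$, in which the rank one cusps are closed leaves of weight $\pi$. If $V_C(M)$ is the volume of $CM$, the \emph{dual volume} is
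\[
V_C^*(M)=V_C(M)-\tfrac12\,\ell_m(\mu).
\]
Mazzoli \cite[Theorem A]{Maz21} proved that $V_C^*$ and $V_C$ have the same infimum over the space $\QD(M)$ of quasi-isometric deformations of $M$, provided that $M$ is convex co-compact with incompressible boundary. We remove both hypotheses, and we replace this lower bound on $V_C^*$ by an exact formula.

\begin{theoremx}\label{thm:A}
Let $M,M'\in\GF(N)$ have boundary data $(m,\mu)$ and $(m',\mu')$. Then
\begin{equation}\label{eq:main}
V_C^*(M)\ \ge\ V_C(M')-\tfrac12\,\ell_m(\mu'),
\end{equation}
with equality if and only if $\mu=\mu'$. In particular,
\[
V_C^*(M)=\max_{M'\in\GF(N)}\bigl(V_C(M')-\tfrac12\ell_m(\mu')\bigr),\qquad
V_C(M')=\min_{M\in\GF(N)}\bigl(V_C^*(M)+\tfrac12\ell_m(\mu')\bigr).
\]
\end{theoremx}

Here $\ell_m(\mu')=+\infty$ if $\mu'$ crosses a cusp curve of $M$. Outside the Fuchsian locus, $\mu=\mu'$ means $M=M'$ \cite{DS24,Dul26}.

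When the boundary is incompressible we can let $\mu'$ tend to $0$ in \eqref{eq:main}, and Mazzoli's theorem follows. In general, compressing discs limit how far $\mu'$ can be scaled down. Let $\beta(M)$ be the infimum of the intersection numbers $i(\mu,\partial D)$ over the essential discs $D$ of $N$ that miss the cusp curves of $M$. We set $\beta(M)=\infty$ if there is no such disc, that is, if $\partial CM$ is incompressible.

\begin{corollaryx}\label{cor:B}
Every $M\in\GF(N)$ satisfies
\[
V_C(M)-\inf_{\QD(M)}V_C\ \ge\ \frac12\Bigl(1-\frac{2\pi}{\beta(M)}\Bigr)\,\ell_m(\mu).
\]
If $\partial CM$ is incompressible, then $\inf_{\QD(M)}V_C^*=\inf_{\QD(M)}V_C$, and $V_C^*(M)$ equals this infimum if and only if $\partial CM$ is totally geodesic.
\end{corollaryx}

The constant $2\pi$ cannot be lowered: a Fuchsian Schottky manifold has $V_C=0$, $\beta=2\pi$ and $\ell_m(\mu)>0$. Theorem \ref{thm:A} gives upper bounds as well. If $M_0$ has zero bending lamination and boundary metric $m_0$, then two applications of \eqref{eq:main} yield
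\[
\tfrac12\,\ell_m(\mu)\ \le\ V_C(M)-V_C(M_0)\ \le\ \tfrac12\,\ell_{m_0}(\mu)\qquad\text{for all }M\in\GF(N).
\]
For a quasi-Fuchsian manifold $M$ we may take any Fuchsian manifold as $M_0$.

To treat the equality case of \eqref{eq:main}, we prove the following rigidity statement.

\begin{theoremx}\label{thm:C}
Two structures in $\GF(N)$ that have the same cusp curves, and the same marked metric on the boundary of the convex core, coincide.
\end{theoremx}

For convex co-compact manifolds this is a conjecture of Thurston, recently proved by Dular and Schlenker \cite{DS26}. Their proof rests on a lower bound, over compact sets, for the Hessian of the dual volume of regions bounded by surfaces of constant curvature, and it also gives infinitesimal rigidity. Our argument is different. It allows cusps, and it does not use their theorem.

Mazzoli's result was modeled on the corresponding theorem of Bridgeman, Brock, and Bromberg for the renormalized volume \cite{BBB19}, and the value of $\inf V_C$ was computed by Storm \cite{Sto07}. The closest precedent for \eqref{eq:main} that we know is due to Choi and Series \cite[Corollary 6.10]{CS06}. They show that $V_C$ is a strictly concave function of the bending angles along a fixed multicurve. Together with the Schl\"afli formula, this gives \eqref{eq:main} for bending laminations supported on a common multicurve. In Theorem \ref{thm:A} the laminations are arbitrary, and they may cross.

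\medskip

As in \cite{Maz21}, we begin with the convex co-compact case and replace $\partial CM$ by the surface of constant curvature $k\in(-1,0)$. We do not follow a gradient flow. Instead we fix $M'$ and add to the dual volume a smooth analogue of $\frac12\ell_m(\mu')$, built from the energy of minimal Lagrangian maps studied by Bonsante, Mondello, and Schlenker \cite{BMS15}. The only critical point of the sum is $M'$, so it is enough to show that the sum is proper. For compressible boundary this holds because a thin compressible tube carries mean curvature about $2\pi$ per unit length, while the added term charges strictly more. Cusps are then reached by approximation.

For Theorem \ref{thm:C}, we use \eqref{eq:main} to show that a non-trivial fiber of the map $M\mapsto m$ contains a segment. The space of geodesic laminations has Hausdorff dimension zero, so at some point this segment has contact of infinite order with a line in Bonahon's shear-bend coordinates. Analytic continuation turns that line into a family of manifolds with constant bending lamination, which is impossible. The analyticity of these coordinates was used for the fibers of the bending map in \cite{DS24,Dul26}.

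Inequality \eqref{eq:main} for convex co-compact manifolds relies only on classical and published results. The extension to cusps, the equality case and Theorem \ref{thm:C} also use the preprints \cite{DS24,Dul26}. We have not been able to decide whether $\ell_m(\mu')$ can be replaced in \eqref{eq:main} by the length of $\mu'$ in the $3$-manifold $M$, which is smaller in general.

\subsection*{Outline of the paper}
Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:estimates} contains the estimates on the mean curvature. Inequality \eqref{eq:main} is proved in Section \ref{sec:cc} for convex co-compact manifolds, and in Section \ref{sec:cusps} in general. Theorem \ref{thm:C} is proved in Section \ref{sec:metric}. Section \ref{sec:proof} completes the proofs of Theorem \ref{thm:A} and Corollary \ref{cor:B}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The convex core}
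The rank one cusps of $M\in\GF(N)$ determine a multicurve $P=P(M)$ in $S$. The surface $\partial CM$ is identified with $\Sigma=S\setminus P$. It has a finite area metric $m\in\Teich(\Sigma)$ and a compactly supported bending lamination $\nu(M)\in\ML(\Sigma)$, and $\mu(M)=\nu(M)+\pi P$. Teichm\"uller spaces and lamination spaces of disconnected surfaces are products over the components. If a measured lamination on $S$ does not cross $P$, its $m$-length is that of its part in $\Sigma$. We write $|\nu|$ for the support of $\nu$.

We call $M$ \emph{Fuchsian} if $CM$ is $2$-dimensional, or equivalently if $V_C(M)=0$. In that case $\partial CM$ consists of the two sides of $CM$, and $\mu(M)$ is a possibly empty multicurve with all weights equal to $\pi$.

\begin{theorem}[\cite{BO04,Lec06}]\label{thm:realize}
A lamination $\mu\in\ML(S)$ is the bending lamination of a non-Fuchsian structure in $\GF(N)$ if and only if
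\begin{enumerate}
\item its closed leaves have weight at most $\pi$;
\item $i(\mu,\partial A)$ has a positive lower bound over the essential annuli $A$;
\item $i(\mu,\partial D)>2\pi$ for every essential disc $D$.
\end{enumerate}
The cusp curves of the structure are the closed leaves of weight $\pi$.
\end{theorem}

We say that $M_n$ converges \emph{strongly} to $M$ if the compact sets of an exhaustion of $M$ admit embeddings in $M_n$ that respect the markings and have bi-Lipschitz constants tending to $1$. We use this term also when $M_n$ is a structure on a Dehn filling of $N$. The next statement is part of \cite[Theorem B]{Dul26}, which extends \cite{DS24}.

\begin{theorem}\label{thm:bending}
A non-Fuchsian structure $M\in\GF(N)$ is determined by $\mu(M)$. If $M_n$ is non-Fuchsian and $\mu(M_n)=t_n\,\mu(M)$ with $t_n\to1$, then $M_n$ converges strongly to $M$.
\end{theorem}

\begin{theorem}[\cite{Bro04,BB04}, see {\cite[Section 4]{Dul26}}]\label{thm:filling}
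Let $N_n$ be obtained by filling all the tori of $\partial N$ along slopes that tend to infinity, and let $M\in\GF(N)$ have no rank one cusps. For large $n$ there is a convex co-compact structure $M_n$ on $N_n$ with the same conformal boundary as $M$. Moreover $M_n\to M$ strongly and $\mu(M_n)\to\mu(M)$.
\end{theorem}

\subsection{Deformation spaces}\label{ssec:def}
The space $\QD(M)$ consists of the structures with cusp curves $P(M)$. By Ahlfors--Bers theory it is a complex manifold isomorphic to $\Teich(\Sigma)$. Let $T\colon\QD(M)\to\Teich(\Sigma)$ record the metric of the boundary of the convex core. The map $(T,\nu)$ is continuous. It is injective, because it determines the conformal boundary.

Let $\Rep(\Sigma)$ be the space of conjugacy classes of representations in $\mathrm{PSL}_2(\C)$, one for each component of $\Sigma$, that send peripheral elements to parabolics. Bending defines a map
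\[
\varphi\colon\Teich(\Sigma)\times\ML(\Sigma)\longrightarrow\Rep(\Sigma),
\]
which by Thurston's work is a local homeomorphism into the smooth part of $\Rep(\Sigma)$. The composition $R=\varphi\circ(T,\nu)$ is the restriction of the holonomy to the boundary, and so it is holomorphic. See \cite{Bon98} for these facts.

The length function $L_\nu(m)=\ell_m(\nu)$ is real analytic on $\Teich(\Sigma)$, and its derivatives are jointly continuous in $(m,\nu)$. Up to a constant factor, its Weil--Petersson symplectic gradient is the earthquake vector $e_\nu\in T_m\Teich(\Sigma)$. For fixed $m$, the map $\nu\mapsto (dL_\nu)_m$ is injective \cite{Ker83,Ker85,Wol83}. The curve $t\mapsto\varphi(m,t\nu)$ extends holomorphically to small complex $t$, continuously in $\nu$, and its derivative at $0$ is $ie_\nu$ \cite{EM87}.

\subsection{Constant Gaussian curvature surfaces}\label{ssec:k}
Let $M$ be convex co-compact and let $k\in(-1,0)$. By \cite{Lab91}, $CM$ lies in a compact convex domain $C_kM$ whose boundary is smooth, strictly convex and of constant curvature $k$. These domains decrease to $CM$ as $k\to-1$. Let $I_k$ and $\III_k$ be the first and third fundamental forms of $\partial C_kM$, and let $H_k>0$ be the trace of its shape operator. The metrics
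\[
h_k=-k\,I_k,\qquad h_k^*=-\frac{k}{k+1}\,\III_k
\]
are hyperbolic. We put $V_k^*(M)=\operatorname{Vol}(C_kM)-\frac12\int_{\partial C_kM}H_k\,da$.

\begin{theorem}[\cite{Lab92a,Sch06}]\label{thm:k}
The map $M\mapsto h_k(M)$ is a $C^1$-diffeomorphism from $\QD(M)$ to $\Teich(S)$, and the map $M\mapsto h_k^*(M)\in\Teich(S)$ is injective. Every closed geodesic of $\III_k$ that is null-homotopic in $M$ has length greater than $2\pi$.
\end{theorem}

Given hyperbolic metrics $h$ and $h^*$ on $S$, there is a unique positive, $h$-self-adjoint Codazzi operator $b$ with $\det b=1$ such that $h(b\cdot,b\cdot)$ is isotopic to $h^*$ \cite{Lab92b,Sch93}. The function
\[
j(h,h^*)=\int_S\tr b\;da_h
\]
is smooth and symmetric on $\Teich(S)^2$, and its differential in the first variable is \cite{BMS15}
\begin{equation}\label{eq:dj}
d_1j(\dot h)=\frac12\int_S\bigl(\dot h,\ (\tr b)\,h-h(b\cdot,\cdot)\bigr)_h\,da_h .
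\end{equation}
For two convex co-compact structures on $N$ we set
\[
J_k(M,M')=c_k\,j\bigl(h_k(M),h_k^*(M')\bigr),\qquad c_k=\frac{\sqrt{k+1}}{-k}.
\]
When $M=M'$ the shape operator is $\sqrt{k+1}\,b$, so $J_k(M,M)=\int H_k\,da$. By \eqref{eq:dj}, the differential Schl\"afli formula (\cite{RS99}, \cite[Proposition 3.1]{Maz21}) takes the form
\begin{equation}\label{eq:schlafli}
dV_k^*(\dot M)=-\tfrac12\,c_k\,(d_1j)_{(h_k(M),\,h_k^*(M))}(\dot h_k).
\end{equation}

As $k\to-1$, the metric $h_k(M)$ tends to $m$, and the $\III_k(M')$-length of each closed curve $\gamma$ tends to $i(\mu',\gamma)$ \cite{Bel17}. Moreover, if $h_n\to m$ and $\theta_n\ell_{h_n^*}(\gamma)\to i(\mu',\gamma)$ for all $\gamma$, then $\theta_n\,j(h_n,h_n^*)\to\ell_m(\mu')$ \cite{BMS15}; see also \cite[Section 2]{Maz19}. Therefore
\begin{equation}\label{eq:limit}
\lim_{k\to-1}J_k(M,M')=\ell_m(\mu').
\end{equation}

\subsection{Transverse cocycles}\label{ssec:cocycles}
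We recall some results of Bonahon \cite{Bon96}; see also \cite[Section 2]{Bon98} for surfaces with cusps. Fix $m\in\Teich(\Sigma)$ and a compact geodesic lamination $\lambda$. The finitely additive real transverse measures of $\lambda$ form a finite dimensional vector space $\Coc(\lambda)$. Shearing defines an embedding $a\mapsto m_a$ of a neighborhood of $0\in\Coc(\lambda)$ in $\Teich(\Sigma)$, with $m_0=m$ and with injective differential $\mathsf D$ at $0$. Bending $m_a$ along $\alpha\in\Coc(\lambda)$ gives a point
\[
\rho(a+i\alpha)\in\Rep(\Sigma)
\]
that depends holomorphically on $a+i\alpha$. If $\alpha$ is a measured lamination supported in $\lambda$, then $\rho(a+i\alpha)=\varphi(m_a,\alpha)$ and $\mathsf D\alpha=e_\alpha$.

We will need the formula for $\rho(i\alpha)$. Identify the universal cover of a component of $(\Sigma,m)$ with $\Hyp^2\subset\Hyp^3$. Let $\mathsf R_g^\theta$ be the rotation of angle $\theta$ about the geodesic $g$. The representation $\rho(i\alpha)$ sends $\gamma$ to $\Theta_\alpha([x,\gamma x])\,\gamma$, where $x\notin\tilde\lambda$ is a base point. The isometry $\Theta_\alpha(\tau)$ depends only on the endpoints of the arc $\tau$, and it is multiplicative under concatenation. For a geodesic arc $\tau$ transverse to $\tilde\lambda$, it is given by the ordered product
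\begin{equation}\label{eq:product}
\Theta_\alpha(\tau)=\Bigl(\prod_{G}\mathsf R_{g_G^-}^{\theta_G}\,\mathsf R_{g_G^+}^{-\theta_G}\Bigr)\,\mathsf R_g^{\alpha(\tau)} .
\end{equation}
Here $G$ runs over the components of $\tau\setminus\tilde\lambda$ other than the first and the last, $g_G^\pm$ are the leaves through the ends of $G$, $\theta_G$ is the $\alpha$-mass of the part of $\tau$ before $G$, and $g$ is the last leaf crossing $\tau$. For a measured lamination $\nu$, the corresponding isometry $\Theta_\nu(\tau)$ is a limit of ordered products of rotations about the leaves that cross $\tau$, with positive angles adding up to $\nu(\tau)$ \cite{EM87}.

\section{Estimates on the mean curvature}\label{sec:estimates}

The goal of this section is Proposition \ref{prop:coercive}. The total bending of a compressible boundary was bounded in terms of its short compressible curves by Bridgeman and Canary \cite{BC05}. We need a bound of this kind with the exact leading constant $2\pi$.

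\begin{lemma}\label{lem:segment}
Let $K\subset\Hyp^3$ be a closed convex set with smooth boundary. If a measurable set $A\subset\partial K$ lies within distance $\delta$ of a geodesic segment of length $w\ge0$, then
\[
\int_A H\,da\le e^{2\delta}(2\pi w+4\pi).
\]
\end{lemma}

\begin{proof}
Let $A_r$ be obtained by moving $A$ a distance $r$ along the outer normals. The principal curvatures are non-negative, so $\Area(A_r)\ge\sinh r\cosh r\int_AH\,da$. The $(r+\delta)$-neighborhood $Z$ of the segment contains $A_r$. Following each normal ray until it leaves $Z$, we see that $A_r$ is contained in the image of $\partial Z$ under the nearest point retraction onto the $r$-neighborhood of $K$. This retraction is $1$-Lipschitz, and hence
\[
\sinh r\cosh r\int_AH\,da\le\Area(\partial Z)=2\pi w\sinh(r+\delta)\cosh(r+\delta)+4\pi\sinh^2(r+\delta).
\]
Divide by $\sinh r\cosh r$ and let $r\to\infty$.
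\end{proof}

Let $M$ be convex co-compact and fix $\delta\in(0,1)$. Let $\mathcal G$ be the set of simple closed geodesics of $(\partial C_kM,I_k)$ that are shorter than $\delta$ and null-homotopic in $M$. For $\gamma\in\mathcal G$, let $A_\gamma$ be the union of the curves equidistant from $\gamma$ that have length at most $\delta$. By the collar lemma the $A_\gamma$ are disjoint annuli, and there are at most $\frac32|\chi(S)|$ of them. Let $w_\gamma$ be the $I_k$-width of $A_\gamma$.

\begin{lemma}\label{lem:upper}
There is a constant $C$, depending only on $k$, $\delta$ and $S$, such that
\[
\int_{\partial C_kM}H_k\,da\le2\pi e^{2\delta}\sum_{\gamma\in\mathcal G}w_\gamma+C .
\]
\end{lemma}

\begin{proof}
Let $K\subset\Hyp^3$ be the preimage of $C_kM$. Each $A_\gamma$ lifts homeomorphically to an annulus in $\partial K$. Let $p,q$ be the ends of an arc of length $w_\gamma$ that crosses this annulus, and let $c$ be one of the equidistant circles in its interior. In the Klein model the closure of $K$ is a ball, and $c$ separates $p$ from $q$ in its boundary sphere. The segment $[p,q]$ therefore meets every singular disc in $K$ bounded by $c$. In particular it meets the geodesic cone over $c$ from a point of $c$. This cone lies in a ball of radius $\delta/2$, so $c$ is within distance $\delta$ of $[p,q]$. Lemma \ref{lem:segment} now gives
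\[
\int_{A_\gamma}H_k\,da\le e^{2\delta}(2\pi w_\gamma+4\pi).
\]

Let $S'$ be the complement of the annuli $A_\gamma$. There is $r=r(k,\delta)>0$ such that the injectivity radius of $\partial K$ exceeds $2r$ at all points above $S'$. Indeed, a very short geodesic loop in $\partial K$ projects to a loop in the collar of a short simple geodesic $\gamma$, and it represents a power of $\gamma$. As $\pi_1(M)$ is torsion-free, $\gamma\in\mathcal G$, and then the loop is based in $A_\gamma$.

For $x\in\partial C_kM$, let $B(x)$ be the ball of radius $r$ about a lift of $x$ in the universal cover of the surface. Its area $v$ depends only on $k$ and $r$. If $B(x)$ meets the preimage of $S'$, then it embeds in $\partial K$, and Lemma \ref{lem:segment} with $w=0$ bounds the integral of $H_k$ over it by $4\pi e^{2r}$. By Fubini's theorem,
\[
v\int_{S'}H_k\,da=\int_{\partial C_kM}\Bigl(\int_{B(x)}\mathbf 1_{S'}H_k\,da\Bigr)da(x)\le4\pi e^{2r}\cdot\frac{2\pi|\chi(S)|}{-k}.\qedhere
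\]
\end{proof}

\begin{lemma}\label{lem:lower}
Suppose that some simple closed geodesics $\gamma$ of $(S,h)$ have disjoint embedded collars of $h$-widths $w_\gamma$. Then $j(h,h^*)\ge\sum_\gamma w_\gamma\,\ell_{h^*}(\gamma)$. Consequently $j(\cdot,h^*)$ is proper on $\Teich(S)$.
\end{lemma}

\begin{proof}
Let $e$ be the unit vector field tangent to the equidistant curves of a collar. Since $b$ is positive, $\tr b\ge|be|$. The integral of $|be|$ along each of these curves is its length for $h(b\cdot,b\cdot)$, which is at least $\ell_{h^*}(\gamma)$. Integrating across the collars gives the inequality.

By the symmetry of $j$, for every simple closed curve $\gamma$ the length $\ell_h(\gamma)$ is at most $j(h,h^*)$ divided by the width of an $h^*$-collar of $\gamma$. Applying this to a filling family of curves gives properness.
\end{proof}

\begin{proposition}\label{prop:coercive}
Given $k\in(-1,0)$ and a convex co-compact structure $M'$, there are $\varepsilon,C>0$ such that every $M\in\QD(M')$ satisfies
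\[
\int_{\partial C_kM}H_k\,da\le(1-\varepsilon)\,J_k(M,M')+C .
\]
\end{proposition}

\begin{proof}
The length spectrum of $\III_k(M')$ is discrete. By Theorem \ref{thm:k}, there is thus a number $\kappa>2\pi$ that bounds from below the $\III_k(M')$-lengths of all compressible curves. Choose $\delta$ so that $2\pi e^{2\delta}<\kappa$. After rescaling the two metrics, Lemma \ref{lem:lower} gives
\[
J_k(M,M')\ge\sum_{\gamma\in\mathcal G}w_\gamma\,\ell_{\III_k(M')}(\gamma)\ge\kappa\sum_{\gamma\in\mathcal G}w_\gamma ,
\]
where the $w_\gamma$ are $I_k(M)$-widths. Now apply Lemma \ref{lem:upper}, and take $1-\varepsilon=2\pi e^{2\delta}/\kappa$.
\end{proof}

\section{The convex co-compact case}\label{sec:cc}

The following lemma is known \cite{BMS15}. We give a short proof based on the decomposition of \cite[Proposition 3.2]{Maz21}.

\begin{lemma}\label{lem:twist}
If $(d_1j)_{(h,h_1^*)}=(d_1j)_{(h,h_2^*)}$, then $h_1^*=h_2^*$ in $\Teich(S)$.
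\end{lemma}

\begin{proof}
Let $b_1,b_2$ be the operators of the two pairs, and solve $\Delta u_i-2u_i=\tr b_i$ on $(S,h)$. The operator $b_i-\nabla^2u_i+u_i\,\mathrm{Id}$ is traceless and divergence-free. It is the $L^2$-projection of $b_i$ to the space of such tensors, which is $T_h\Teich(S)$. By \eqref{eq:dj} the two projections agree, so
\[
b_1-b_2=\nabla^2u-u\,\mathrm{Id},\qquad u=u_1-u_2 .
\]
At a positive maximum of $u$ we would have $0<b_1<b_2$, contradicting $\det b_1=\det b_2$. A negative minimum is excluded in the same way. Hence $u=0$ and $b_1=b_2$.
\end{proof}

\begin{proposition}\label{prop:k}
For all convex co-compact $M,M'\in\GF(N)$ and all $k\in(-1,0)$,
\[
V_k^*(M)+\tfrac12J_k(M,M')\ge\operatorname{Vol}(C_kM').
\]
\end{proposition}

\begin{proof}
Fix $M'$ and call the left-hand side $F(M)$. Since volumes are non-negative, Proposition \ref{prop:coercive} gives $F\ge\frac\varepsilon2J_k(\cdot,M')-\frac C2$. By Lemma \ref{lem:lower} and Theorem \ref{thm:k}, $F$ attains its minimum at some $M$. By \eqref{eq:schlafli},
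\[
0=dF(\dot M)=\tfrac12c_k\Bigl((d_1j)_{(h_k(M),\,h_k^*(M'))}-(d_1j)_{(h_k(M),\,h_k^*(M))}\Bigr)(\dot h_k)
\]
for every $\dot M$. Theorem \ref{thm:k} says that $\dot h_k$ is an arbitrary tangent vector. So $h_k^*(M)=h_k^*(M')$ by Lemma \ref{lem:twist}, and then $M=M'$ by Theorem \ref{thm:k}. Finally, $F(M')=\operatorname{Vol}(C_kM')$.
\end{proof}

\begin{corollary}\label{cor:cc}
Inequality \eqref{eq:main} holds when $M$ and $M'$ are convex co-compact.
\end{corollary}

\begin{proof}
Let $k\to-1$ in Proposition \ref{prop:k}, and apply \eqref{eq:limit} to the pairs $(M,M')$ and $(M,M)$.
\end{proof}

\section{Manifolds with cusps}\label{sec:cusps}

We will open the rank one cusps by scaling the bending lamination. This requires a uniform version of the disc condition, which follows from the usual Gauss--Bonnet argument.

\begin{lemma}\label{lem:gap}
If $M\in\GF(N)$ is not Fuchsian, then $\inf_D i(\mu,\partial D)>2\pi$, where $D$ runs over all essential discs.
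\end{lemma}

\begin{proof}
Choose a finite connected graph $\Gamma$ in the interior of $CM$ that carries $\pi_1(M)$, and put $r=d(\Gamma,\partial CM)>0$. Identify $N$ with $CM$ minus small cusp neighborhoods. Represent $\partial D$ by a closed geodesic of $\partial CM$ if it misses $P$. Otherwise, represent it by geodesics of $\partial CM$ that run from cusp to cusp, truncated and joined by short segments across the cusps. Lift the result to a closed curve $c$ in $\Hyp^3$. The total curvature of a geodesic of $\partial CM$ is at most its bending measure, and each passage across a cusp contributes $\pi+o(1)$ as the cusp neighborhoods shrink. So $c$ has total curvature at most $i(\mu,\partial D)+o(1)$.

A lift of $D$ cuts the universal cover of $N$ into two non-compact pieces. The preimage $\tilde\Gamma$ is connected and goes arbitrarily far into both. By intersection numbers modulo $2$, $\tilde\Gamma$ meets every singular disc spanned by $c$ in the convex hull of $c$. Hence this hull contains a point $y$ with $d(y,c)\ge r$.

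The geodesic cone over $c$ with vertex $y$ has cone angle $\theta\ge2\pi$, because the radial projection of $c$ lies in no open hemisphere. Its area is at least $\theta(\cosh r-1)$. By the Gauss--Bonnet formula, the total curvature of $c$ is at least $\theta$ plus this area. Therefore $i(\mu,\partial D)\ge2\pi\cosh r$.
\end{proof}

\begin{lemma}\label{lem:cont}
Let $M\in\GF(N)$ be non-Fuchsian. Let $M_n\to M$ strongly, where the $M_n$ either belong to $\GF(N)$ and have no rank one cusps, or are as in Theorem \ref{thm:filling}. Then $V_C(M_n)\to V_C(M)$, and the boundary metrics $m_n$ converge to $m$ in the augmented Teichm\"uller space of $S$. In particular $\ell_{m_n}(\eta)\to\ell_m(\eta)$ for every $\eta\in\ML(S)$ that does not cross $P(M)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1]{McM99}, the limit sets and the truncated convex cores converge. The convergence of the volumes is Taylor's theorem \cite{Tay97} in the first case. In the second case it follows because a filling tube has volume at most half the area of its boundary, so that the truncated parts are uniformly small.

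Let $\gamma$ be a closed curve in $\Sigma$, possibly peripheral. It has representatives in $M\setminus CM$ of length arbitrarily close to $\ell_m(\gamma)$. For large $n$, the image of such a representative in $M_n$ lies outside $CM_n$, and the nearest point retraction to $\partial CM_n$ does not increase its length. Thus $\limsup\ell_{m_n}(\gamma)\le\ell_m(\gamma)$. It follows that $P(M)$ is pinched, and that every subsequence of $(m_n)$ has a limit point $m_\infty\in\Teich(\Sigma)$ with $\ell_{m_\infty}\le\ell_m$. This inequality forces $m_\infty=m$ \cite[Theorem 3.1]{Thu86}.
\end{proof}

\begin{proposition}\label{prop:ineq}
Inequality \eqref{eq:main} holds for all $M,M'\in\GF(N)$.
\end{proposition}

\begin{proof}
Suppose first that neither structure has rank one cusps. If $\partial N$ contains no torus, this is Corollary \ref{cor:cc}. Otherwise, fill both structures along the same slopes and apply Corollary \ref{cor:cc} in $N_n$. By Theorem \ref{thm:filling} and Lemma \ref{lem:cont}, every term of \eqref{eq:main} passes to the limit.

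Next we claim that every $M\in\GF(N)$ is approximated by structures $M_n\in\GF(N)$ without rank one cusps, in such a way that $\mu(M_n)=t_n\mu$ with $t_n\to1$ and the conclusions of Lemma \ref{lem:cont} hold. If $M$ is Fuchsian, replace the cusps of the surface $CM$ by shorter and shorter geodesic boundary components, with $t_n=1$. If $M$ is not Fuchsian, Lemma \ref{lem:gap} shows that $t\mu$ satisfies the conditions of Theorem \ref{thm:realize} for $t<1$ close to $1$, and it has no leaf of weight $\pi$. The claim then follows from Theorem \ref{thm:bending} and Lemma \ref{lem:cont}.

In the general case we may assume that $\mu'$ does not cross $P(M)$. Approximate $M$ and $M'$ as in the claim. The first step gives
\[
V_C(M_n)-\tfrac12t_n\,\ell_{m_n}(\mu)\ge V_C(M_n')-\tfrac12t_n'\,\ell_{m_n}(\mu'),
\]
and we let $n\to\infty$.
\end{proof}

\section{The metric on the boundary of the convex core}\label{sec:metric}

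In this section we fix the cusp curves $P$, and we write $\QD$ for the corresponding deformation space. Let $M_1,M_2\in\QD$ have metrics $m_1,m_2$ and laminations $\nu_1,\nu_2\in\ML(\Sigma)$. Applying Proposition \ref{prop:ineq} in both orders, we obtain
\begin{equation}\label{eq:two}
L_{\nu_1}(m_1)-L_{\nu_1}(m_2)\ \le\ 2\bigl(V_C^*(M_2)-V_C^*(M_1)\bigr)\ \le\ L_{\nu_2}(m_1)-L_{\nu_2}(m_2).
\end{equation}
The first lemma adapts Minty's argument for monotone operators \cite{Min62}.

\begin{lemma}\label{lem:minty}
Let $M_0\ne M_1$ be points of $\QD$ with $T(M_0)=T(M_1)=m$. Then there is a continuous path $M_s\in T^{-1}(m)$, defined for small $s\ge0$, whose laminations $\nu_s$ satisfy
\[
e_{\nu_s}=e_{\nu_0}+s\,e,\qquad\text{where } e=e_{\nu_1}-e_{\nu_0}\ne0 .
\]
\end{lemma}

\begin{proof}
We have $e\ne0$ because $(T,\nu)$ and $\nu\mapsto e_\nu$ are injective. Choose coordinates near $m$ and a small open neighborhood $W$ of $\{M_0,M_1\}$. For $M\in W$, let $x(M)\in\R^d$ be the coordinates of $T(M)$, and let $p(M)\in\R^d$ be those of $-dL_{\nu(M)}$ at $T(M)$. The second derivatives of the functions $L_{\nu(M)}$, $M\in W$, are uniformly bounded near $m$. Expanding the two outer terms of \eqref{eq:two}, we find a constant $C$ such that
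\[
\langle p(M)-p(M'),\,x(M)-x(M')\rangle\ge-C\,|x(M)-x(M')|^2\qquad\text{on }W\times W .
\]
So the continuous map $\Psi=p+(C+1)x$ satisfies
\begin{equation}\label{eq:monotone}
\langle\Psi(M)-\Psi(M'),\,x(M)-x(M')\rangle\ge|x(M)-x(M')|^2 .
\end{equation}
If $\Psi(M)=\Psi(M')$, then $x$ and $p$ agree at $M$ and $M'$, and hence $M=M'$. As $\dim\QD=d$, invariance of domain shows that $\Psi$ is an open embedding. For small $s$ we can therefore define $M_s$ by $\Psi(M_s)=(1-s)\Psi(M_0)+s\Psi(M_1)$.

Write \eqref{eq:monotone} for the pairs $(M_s,M_0)$ and $(M_s,M_1)$, and add the two inequalities with weights $1-s$ and $s$. Since $x(M_0)=x(M_1)$, the left-hand side vanishes, and so $x(M_s)=x(M_0)$. It follows that $p(M_s)=(1-s)p(M_0)+sp(M_1)$, which is the assertion.
\end{proof}

Fix $m\in\Teich(\Sigma)$. On each component of $\Sigma$, we measure the distance between compact geodesic laminations by the Hausdorff distance between their lifts to the projective tangent bundle, and we treat the empty lamination as an isolated point. Let $d_H$ be the maximum of these distances over the components.

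\begin{lemma}\label{lem:dim}
Let $s\mapsto\lambda_s$ be any map from an interval to the set of compact geodesic laminations of $\Sigma$. For almost every $t$ there is a sequence $s_n\to t$, with $s_n\ne t$, such that $d_H(\lambda_{s_n},\lambda_t)\le|s_n-t|^n$.
\end{lemma}

\begin{proof}
Zhu and Bonahon \cite[Theorem 1]{ZB04} prove that the space of geodesic laminations of a compact negatively curved surface with geodesic boundary has Hausdorff dimension $0$. They do so by covering it with sets of diameter at most $e^{-r}$, whose number is polynomial in $r$. This bound passes to finite products. It also applies when there are cusps, since we can modify the metric deep in the cusps, where compact laminations do not enter. So our space of laminations has Hausdorff dimension $0$.

If the conclusion fails at $t$, then $t$ belongs to one of the sets
\[
E_n=\{t:\ d_H(\lambda_s,\lambda_t)>|s-t|^n\text{ whenever }0<|s-t|<1/n\}.
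\]
On a subset of $E_n$ of diameter less than $1/n$, the map $\lambda_t\mapsto t$ is well defined and $\frac1n$-H\"older. Hence each $E_n$ has Hausdorff dimension $0$.
\end{proof}

The next lemma is a quantitative form of Bonahon's comparison between bending along measured laminations and bending along cocycles \cite[Proposition 5]{Bon98}.

\begin{lemma}\label{lem:approx}
Let $\lambda$ be a compact geodesic lamination and let $\mathcal K\subset\ML(\Sigma)$ be compact. If $\delta>0$ is small, $\nu\in\mathcal K$ and $d_H(|\nu|,\lambda)\le\delta$, then there is $\alpha\in\Coc(\lambda)$ such that
\begin{enumerate}
\item $\varphi(m,\nu)$ and $\rho(i\alpha)$ have representatives whose values on a fixed generating set are bounded and differ by $O(\delta^{1/2})$;
\item $e_\nu-\mathsf D\alpha=O(\delta^{1/4})$.
\end{enumerate}
The constants depend only on $m$, $\lambda$ and $\mathcal K$.
\end{lemma}

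\begin{proof}
We may assume that $\Sigma$ is connected and that $\lambda$ is not empty.

\emph{Step 1: the cocycle.} Choose a thin train track neighborhood $U$ that carries $\lambda$ snugly, with a geodesic tie in each edge. The elements of $\Coc(\lambda)$ correspond linearly and bijectively to the systems of edge weights that satisfy the switch relations \cite{Bon97}. For small $\delta$ the track $U$ also carries $\nu$. Let $\alpha$ be the cocycle with the same weights as $\nu$. It stays in a bounded set.

We claim that $\alpha$ and $\nu$ give the same mass to every subarc of a tie whose endpoints are at distance more than $\delta$ from $\lambda$. For small $\delta$, the points of a component of $\Sigma\setminus\lambda$ at distance more than $\delta$ from $\lambda$ form a connected set. This set misses $|\nu|$ and reaches outside $U$. So each such point $x\in U$ can be joined to $\partial U$ by a path in $U$ that misses $\lambda\cup|\nu|$. As $x$ moves along the path, consider the mass of the part of its tie on a given side of $x$. This mass is constant inside an edge, it changes by a signed sum of edge weights at each switch, and it ends as $0$ or as an edge weight. It is therefore the same for $\alpha$ and for $\nu$, which proves the claim.

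\emph{Step 2: comparison along a tie.} Each generator is represented by a finite concatenation of the chosen ties and of arcs that miss the interior of $U$. Along the latter arcs there is no bending. It is thus enough for (1) to show that, for a lift $\tau$ of a chosen tie,
\begin{equation}\label{eq:compare}
\Theta_{t\nu}(\tau)-\Theta_{t\alpha}(\tau)=O(\delta^{1/2})\qquad\text{uniformly in }t\in[0,1].
\end{equation}

Call the components of $\tau\setminus\tilde\lambda$ \emph{gaps}. They have full measure in $\tau$. The short gaps lie in the finitely many spikes of $\Sigma\setminus\lambda$, along which their lengths decay exponentially. Hence the gaps shorter than $\eta$ have total length $O(\eta\log(1/\eta))=O(\eta^{1/2})$. By transversality, there is a constant $\kappa$ such that a leaf of $\tilde\lambda$ passing within $\delta$ of a point $y\in\tau$ crosses $\tau$ within $\kappa\delta$ of $y$.

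Cut $\tau$ at the midpoints of the gaps longer than $4\kappa\delta$, other than the first and the last gap. This gives arcs $\tau_1,\dots,\tau_n$ whose endpoints are at distance more than $\delta$ from $\tilde\lambda$. By Step 1,
\[
a_l:=\nu(\tau_l)=\alpha(\tau_l)\ge0,\qquad\textstyle\sum_l a_l=O(1).
\]
Let $\varepsilon_l$ be the length of the smallest subarc containing $\tau_l\cap\tilde\lambda$. Then $\sum_l\varepsilon_l=O(\delta^{1/2})$.

Let $g_l$ be the last leaf of $\tilde\lambda$ that crosses $\tau_l$. Disjoint geodesics through points at distance $\varepsilon$ are $O(\varepsilon)$-close near those points. So the leaves of $\tilde\lambda$ that cross $\tau_l$ are $O(\varepsilon_l)$-close to $g_l$. A leaf of $\tilde\nu$ that crosses $\tau_l$ is $\delta$-close to a leaf of $\tilde\lambda$, which crosses $\tau_l$ by the choice of the cuts. Consequently
\[
\Theta_{t\nu}(\tau_l)=\mathsf R_{g_l}^{ta_l}+O\bigl(a_l(\varepsilon_l+\delta)\bigr).
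\]
The rotations about geodesics that meet $\tau$ form a compact family, and they depend smoothly on the axis. Thus the factor of a gap $G$ in \eqref{eq:product} is $\mathrm{Id}+O(\operatorname{length}G)$, whatever the angle $\theta_G$, and
\[
\Theta_{t\alpha}(\tau_l)=\mathsf R_{g_l}^{ta_l}+O(\varepsilon_l).
\]
Both matrices have operator norm at most $\exp O(a_l+\varepsilon_l)$, so all partial products over $l$ are uniformly bounded. Exchanging the factors one at a time gives \eqref{eq:compare}.

\emph{Step 3: the derivatives.} Consider the curves $t\mapsto\varphi(m,t\nu)$ and $t\mapsto\rho(it\alpha)$ in a chart around their common initial point. Their derivatives at $0$ are $ie_\nu$ and $i\mathsf D\alpha$. They extend holomorphically to a fixed disc with a uniform bound, so their second derivatives are uniformly bounded near $0$. By \eqref{eq:compare} they differ by $O(\delta^{1/2})$. Evaluating at $t=\delta^{1/4}$ gives (2).
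\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Suppose that $T$ is not injective, and let $M_s$ be the path of Lemma \ref{lem:minty}. The laminations $\nu_s$ are distinct, and only countably many laminations belong to Fuchsian structures. By Lemma \ref{lem:dim}, we can choose $t$ and $s_n\to t$, with $s_n\ne t$, such that $\nu_t$ belongs to no Fuchsian structure and
\[
d_H(|\nu_{s_n}|,|\nu_t|)\le\delta_n:=|s_n-t|^n .
\]
Put $\lambda=|\nu_t|$, and let $\alpha_n\in\Coc(\lambda)$ be given by Lemma \ref{lem:approx} for $\nu_{s_n}$. Since $\mathsf D\nu_t=e_{\nu_t}$, we have
\[
\mathsf D(\alpha_n-\nu_t)=(s_n-t)\,e+O(\delta_n^{1/4}).
\]
Dividing by $s_n-t$ and letting $n\to\infty$ shows that $e=\mathsf D\sigma$ for some non-zero $\sigma\in\Coc(\lambda)$. As $\mathsf D$ is injective, $\alpha_n=\nu_t+(s_n-t)\sigma+O(\delta_n^{1/4})$. By Lemma \ref{lem:approx}(1), in a chart around $R(M_t)$,
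\begin{equation}\label{eq:contact}
\rho\bigl(i\nu_t+i(s_n-t)\sigma\bigr)=R(M_{s_n})+O\bigl(|s_n-t|^{n/4}\bigr).
\end{equation}

The map $R$ is holomorphic and locally injective. By the finite mapping theorem, it sends an arbitrarily small neighborhood $W$ of $M_t$ onto an analytic subset of a neighborhood of $R(M_t)$. Let $f$ be a holomorphic function that vanishes on $R(W)$. By \eqref{eq:contact}, the holomorphic function $z\mapsto f(\rho(i\nu_t+z\sigma))$ cannot have a zero of finite order at $z=0$, so it vanishes identically. Hence $\rho(i\nu_t+z\sigma)\in R(W)$ for all small $z\in\C$.

Now take $z$ real. Then $\rho(i\nu_t+z\sigma)=\varphi(m_{z\sigma},\nu_t)$. Since $\varphi$ is injective near $(m,\nu_t)$, some structure in $W$ has boundary data $(m_{z\sigma},\nu_t)$. For small $z\ne0$ we have $m_{z\sigma}\ne m$. We have found two distinct non-Fuchsian structures with the same bending lamination, contradicting Theorem \ref{thm:bending}.
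\end{proof}

\begin{corollary}\label{cor:critical}
Let $\eta\in\ML(\Sigma)$. If $M$ minimizes $V_C^*+\frac12L_\eta\circ T$ over $\QD$, then $\nu(M)=\eta$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:C} and invariance of domain, $T$ is a homeomorphism onto an open subset of $\Teich(\Sigma)$. In particular $\nu_2\to\nu_1$ in \eqref{eq:two} when $m_2\to m_1$. So \eqref{eq:two} shows that $V_C^*\circ T^{-1}$ is differentiable at $T(M)$, with differential $-\frac12dL_{\nu(M)}$. At a minimum we get $dL_{\nu(M)}=dL_\eta$, and hence $\nu(M)=\eta$.
\end{proof}

\section{The proof of Theorem \ref{thm:A}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The inequality is Proposition \ref{prop:ineq}. If $\mu=\mu'$, it reads $V_C(M)\ge V_C(M')$, and by symmetry it is an equality.

Conversely, assume that equality holds. Then $\mu'$ does not cross $P=P(M)$, so
\[
\mu'=\eta+\sum_la_lP_l,\qquad\eta\in\ML(\Sigma),\quad0\le a_l\le\pi,
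\]
where the $P_l$ are the components of $P$. Since \eqref{eq:main} holds on all of $\QD(M)$, the structure $M$ minimizes $V_C^*+\frac12L_\eta\circ T$. Corollary \ref{cor:critical} gives $\eta=\nu(M)$, and therefore $V_C(M)=V_C(M')$. In particular the two structures are both Fuchsian or both non-Fuchsian. It remains to exclude that $a_l<\pi$ for some $l$.

In the non-Fuchsian case, $\mu''=\frac12(\mu+\mu')$ satisfies the conditions of Theorem \ref{thm:realize}. Let $M''$ realize it, with metric $m''$. The weight of $P_l$ in $\mu''$ is less than $\pi$, so $\ell_{m''}(P_l)>0$ and $\ell_{m''}(\mu')<\ell_{m''}(\mu'')$. Also $\ell_m(\mu'')=\ell_m(\mu)$. Applying \eqref{eq:main} to the pairs $(M'',M')$ and $(M,M'')$ gives $V_C(M')<V_C(M'')\le V_C(M)$, a contradiction.

In the Fuchsian case all weights equal $\pi$, so $|\mu'|$ is a proper sub-multicurve of $|\mu|$. The fundamental group of every component of $S\setminus|\mu|$ or of $S\setminus|\mu'|$ injects in $\pi_1(N)$ with index at most $2$. But the component of $S\setminus|\mu'|$ that contains $P_l$ has a component of $S\setminus|\mu|$ as a proper essential subsurface, and the corresponding subgroup has infinite index. This is again a contradiction.
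\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
Write $\beta=\beta(M)$ and $\mu=\nu+\pi P$. Suppose first that $M$ is Fuchsian, so that the left-hand side is $0$. If the surface $CM$ has no geodesic boundary, then $\ell_m(\mu)=0$. Otherwise, an essential arc of $CM$ with both ends on the geodesic boundary spans an essential disc that misses $P$, and this disc shows that $\beta\le2\pi$. In both cases the inequality holds.

Now let $M$ be non-Fuchsian. For $2\pi/\beta<t\le1$, put $\mu_t=t\nu+\pi P$. This lamination clearly satisfies conditions (1) and (2) of Theorem \ref{thm:realize}. To check (3), let $D$ be an essential disc.
\begin{itemize}
\item If $i(P,\partial D)=0$, then $i(\mu_t,\partial D)\ge t\beta>2\pi$.
\item If $i(P,\partial D)\ge2$, then $i(\mu_t,\partial D)\ge2\pi$. Equality would force $i(\mu,\partial D)=2\pi$, which is impossible.
\item If $i(P,\partial D)=1$, join two copies of $D$ by a band along the component of $P$ that it meets. This gives an essential disc that misses $P$, so $\beta\le2\,i(\nu,\partial D)$. Hence $i(\mu_t,\partial D)\ge\pi+t\beta/2>2\pi$.
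\end{itemize}
So $\mu_t$ is realized by some $M_t\in\QD(M)$, and \eqref{eq:main} gives
\[
V_C(M)-V_C(M_t)\ge\tfrac12(1-t)\,\ell_m(\mu).
\]
Letting $t$ decrease to $2\pi/\beta$ proves the inequality of the corollary.

If $\partial CM$ is incompressible, then $\beta=\infty$ throughout $\QD(M)$, and the inequality says that $V_C^*\ge\inf V_C$. Since $V_C^*\le V_C$, the two infima agree. If $M$ attains the infimum of $V_C^*$, then $\nu(M)=0$ by Corollary \ref{cor:critical} with $\eta=0$. Conversely, if $\nu(M)=0$, then \eqref{eq:main} gives $V_C^*(M')\ge V_C(M)=V_C^*(M)$ for every $M'\in\QD(M)$.
\end{proof}

\begin{thebibliography}{BMS15}

\bibitem[BB04]{BB04} J. Brock and K. Bromberg, \emph{On the density of geometrically finite Kleinian groups}, Acta Math. 192 (2004).

\bibitem[BBB19]{BBB19} M. Bridgeman, J. Brock, and K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).

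\bibitem[BC05]{BC05} M. Bridgeman and R. Canary, \emph{Bounding the bending of a hyperbolic $3$-manifold}, Pacific J. Math. 218 (2005).

\bibitem[Bel17]{Bel17} M. Belraouti, \emph{Asymptotic behavior of Cauchy hypersurfaces in constant curvature space-times}, Geom. Dedicata 190 (2017).

\bibitem[BMS15]{BMS15} F. Bonsante, G. Mondello, and J.-M. Schlenker, \emph{A cyclic extension of the earthquake flow II}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[BO04]{BO04} F. Bonahon and J.-P. Otal, \emph{Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension $3$}, Ann. of Math. 160 (2004).

\bibitem[Bon96]{Bon96} F. Bonahon, \emph{Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form}, Ann. Fac. Sci. Toulouse Math. 5 (1996).

\bibitem[Bon97]{Bon97} F. Bonahon, \emph{Transverse H\"older distributions for geodesic laminations}, Topology 36 (1997).

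\bibitem[Bon98]{Bon98} F. Bonahon, \emph{Variations of the boundary geometry of $3$-dimensional hyperbolic convex cores}, J. Differential Geom. 50 (1998).

\bibitem[Bro04]{Bro04} K. Bromberg, \emph{Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives}, J. Amer. Math. Soc. 17 (2004).

\bibitem[CS06]{CS06} Y.-E. Choi and C. Series, \emph{Lengths are coordinates for convex structures}, J. Differential Geom. 73 (2006).

\bibitem[DS24]{DS24} B. Dular and J.-M. Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by their pleating lamination}, arXiv:2403.10090.

\bibitem[DS26]{DS26} B. Dular and J.-M. Schlenker, \emph{Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core}, arXiv:2612.00396.

\bibitem[Dul26]{Dul26} B. Dular, \emph{Bending parameterization of geometrically finite hyperbolic manifolds}, arXiv:2609.29450.

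\bibitem[EM87]{EM87} D. B. A. Epstein and A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111 (1987).

\bibitem[Ker83]{Ker83} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem[Ker85]{Ker85} S. Kerckhoff, \emph{Earthquakes are analytic}, Comment. Math. Helv. 60 (1985).

\bibitem[Lab91]{Lab91} F. Labourie, \emph{Probl\`eme de Minkowski et surfaces \`a courbure constante dans les vari\'et\'es hyperboliques}, Bull. Soc. Math. France 119 (1991).

\bibitem[Lab92a]{Lab92a} F. Labourie, \emph{M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension $3$}, J. Differential Geom. 35 (1992).

\bibitem[Lab92b]{Lab92b} F. Labourie, \emph{Surfaces convexes dans l'espace hyperbolique et $\mathbb{CP}^1$-structures}, J. London Math. Soc. 45 (1992).

\bibitem[Lec06]{Lec06} C. Lecuire, \emph{Plissage des vari\'et\'es hyperboliques de dimension $3$}, Invent. Math. 164 (2006).

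\bibitem[Maz19]{Maz19} F. Mazzoli, \emph{Constant Gaussian curvature foliations and Schl\"afli formulas of hyperbolic $3$-manifolds}, arXiv:1910.06203.

\bibitem[Maz21]{Maz21} F. Mazzoli, \emph{The infimum of the dual volume of convex co-compact hyperbolic $3$-manifolds}, arXiv:2101.09380.

\bibitem[McM99]{McM99} C. McMullen, \emph{Hausdorff dimension and conformal dynamics I: strong convergence of Kleinian groups}, J. Differential Geom. 51 (1999).

\bibitem[Min62]{Min62} G. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962).

\bibitem[RS99]{RS99} I. Rivin and J.-M. Schlenker, \emph{The Schl\"afli formula in Einstein manifolds with boundary}, Electron. Res. Announc. Amer. Math. Soc. 5 (1999).

\bibitem[Sch93]{Sch93} R. Schoen, \emph{The role of harmonic mappings in rigidity and deformation problems}, in Complex geometry (Osaka, 1990), Dekker, 1993.

\bibitem[Sch06]{Sch06} J.-M. Schlenker, \emph{Hyperbolic manifolds with convex boundary}, Invent. Math. 163 (2006).

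\bibitem[Sto07]{Sto07} P. Storm, \emph{Hyperbolic convex cores and simplicial volume}, Duke Math. J. 140 (2007).

\bibitem[Tay97]{Tay97} E. Taylor, \emph{Geometric finiteness and the convergence of Kleinian groups}, Comm. Anal. Geom. 5 (1997).

\bibitem[Thu86]{Thu86} W. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem[Wol83]{Wol83} S. Wolpert, \emph{On the symplectic geometry of deformations of a hyperbolic surface}, Ann. of Math. 117 (1983).

\bibitem[ZB04]{ZB04} X. Zhu and F. Bonahon, \emph{The metric space of geodesic laminations on a surface: I}, Geom. Topol. 8 (2004).

\end{thebibliography}

\end{document}
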